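\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\newtheorem{step}{Step}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\RP}{\mathbb{RP}^3}
\newcommand{\hM}{\widehat{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}

\begin{document}

\title{Short certificates for recognizing Seifert fiber spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that deciding whether a triangulated compact orientable 3-manifold is a Seifert fiber space is in NP. The problem is also in coNP, assuming the quasi-Riemann hypothesis for Dedekind zeta functions, a proof of which has recently been announced.
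\end{abstract}
\maketitle

\section{Introduction}

Once a class of 3-manifolds can be recognized from a triangulation, one wants to know how hard the recognition is. In 2002, Li \cite{Li} gave an algorithm that recognizes Seifert fiber spaces by searching for an immersed vertical torus. Geometrization has since made the whole homeomorphism problem decidable in elementary recursive time \cite{K2}, but certificates of polynomial size are known only for special classes. Schleimer \cite{Sch} and Ivanov \cite{Iv} showed that 3-sphere recognition is in NP. Lackenby and Schleimer \cite{LS} did the same for elliptic manifolds. Jackson did so for Seifert fiber spaces with nonempty boundary \cite{J1} and for closed Euclidean and Nil manifolds \cite{J3}, and Baroni \cite{Ba} for surface bundles. These results leave open the closed Seifert fiber spaces over hyperbolic orbifolds, among them the small Seifert fiber spaces that were the main difficulty in \cite{Li}. In this paper we treat all Seifert fiber spaces.

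\begin{thm}\label{T1}
The problem of deciding whether a triangulated compact orientable 3-manifold is a Seifert fiber space is in NP.
\end{thm}

We also certify the negative answer. This uses the \emph{quasi-Riemann hypothesis} (QRH), which says that for some $\delta>0$ no Dedekind zeta function has a zero with real part greater than $1-\delta$. It is weaker than the generalized Riemann hypothesis. As Baldwin and Sivek report in \cite{BS}, Cureton and Thorner have announced a machine-checked proof of QRH, building on work of OpenAI. We follow \cite{BS} in keeping it as a stated hypothesis. Theorem~\ref{T1} does not depend on it.

\begin{thm}\label{T2}
Assuming QRH, the problem in Theorem~\ref{T1} is also in coNP.
\end{thm}

A closed manifold $M$ is the 3-sphere if and only if $M\# T^3$ is a Seifert fiber space. So Theorem~\ref{T2} contains the statement that 3-sphere recognition is in coNP \cite{Z,BS}. We use that statement, and no proof of it without QRH is known. We also obtain the closed case of a theorem that Haraway and Hoffman \cite{HH} proved for cusped manifolds.

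\begin{cor}\label{C3}
Among closed orientable irreducible 3-manifolds, hyperbolicity is in coNP. Assuming QRH, it is in coNP among all closed orientable 3-manifolds.
\end{cor}

The key case of Theorem~\ref{T1} is a small Seifert fiber space with a singular fiber of large multiplicity. Such a manifold need not have any Haken cover of polynomial degree. Like Li, and Scott \cite{S1} before him, we study an immersed vertical torus of least weight or area, but we neither bound its weight nor put it in the certificate. Instead we show in section~\ref{S2} that its complement contains a homotopically nontrivial knot which crosses each face of the triangulation at most ten times. Drilling out this knot turns an embedded vertical torus into a JSJ torus or a boundary torus, and we can then cut along it. In section~\ref{S3} we show how to compare fiber slopes across a normal torus of exponential weight. In section~\ref{S4} we distinguish hyperbolic manifolds from Seifert fiber spaces by twisted cohomology over a finite field. The certificates are assembled in section~\ref{S5}.

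The idea of certifying a non-Haken manifold by a short curve comes from Lackenby and Schleimer \cite{LS}, who find their curve using a Heegaard torus. Our use of parallelity bundles follows Lackenby \cite{La}. Certifying by representations modulo a prime is due to Kuperberg \cite{K1}, and Hoffman and Petersen \cite{HP} used it to distinguish Seifert fiber spaces from lens spaces.

\section{Short knots}\label{S2}

\begin{notation}
Unless stated otherwise, 3-manifolds are orientable. The input is a triangulation with $t$ tetrahedra, which we make simplicial by two barycentric subdivisions. We write $N_F$ for the manifold $N$ cut along a surface $F$. The \emph{weight} of $F$ is its number of intersections with the 1-skeleton. We say that we can \emph{certify} a property if it has certificates of size $\poly(t)$ that can be verified in polynomial time.

A Seifert fiber space is of \emph{hyperbolic type} if its base orbifold has negative Euler characteristic. Such a space is irreducible and has incompressible boundary. Its fibration is unique up to isotopy, and its essential annuli and tori are isotopic to vertical ones. See \cite{S2,AFW} for these facts, and for geometrization, which we use freely.
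\end{notation}

In this section $M$ is a Seifert fiber space of hyperbolic type whose base orbifold $Q$ is a sphere with three cone points, of orders $a\le b\le c$. Note that $b\ge3$ and that $M$ contains no embedded incompressible torus. Our goal is the following.

\begin{theorem}\label{T:knot}
There are universal constants $c_0$ and $C$ with the following property. If $c\ge c_0$, then for every triangulation of $M$ there is a homotopically nontrivial knot $J\subset M$ such that
\begin{enumerate}
\item $J$ meets each tetrahedron in at most $C$ straight line segments;
\item $M-J$ contains a singular torus that is $\pi_1$-injective in $M$.
\end{enumerate}
\end{theorem}

Let $\Delta$ be the orbifold fundamental group of $Q$, acting on $\HH$, and let $Z\in\HH$ lie over the cone point of order $c$. Let $\hM\cong\HH\times S^1$ be the cover of $M$ corresponding to the subgroup generated by a regular fiber. Its deck group is $\Delta$, and the projection $\psi:\hM\to\HH$ is equivariant. We give $\hM$ the lifted triangulation. Put $\epsilon=1/100$.

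\begin{lemma}\label{L:axis}
There is a constant $c_0$ such that, if $c\ge c_0$, then $\Delta$ contains a hyperbolic element $g$ such that every translate of its axis misses $Z$ and subtends an angle less than $\epsilon$ at $Z$.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be the standard generators of orders $a$ and $b$. They are elliptic with distinct fixed points, so $g=[x,y]$ is hyperbolic \cite[\S7.39]{Be}. Since $x$, $y$ and $xy$ are elliptic, the identity
\[
\tr[x,y]=\tr^2x+\tr^2y+\tr^2xy-\tr x\,\tr y\,\tr xy-2
\]
gives $|\tr g|\le22$. So $g$ has translation length less than $7$.

Consider a triangle of the tessellation with a vertex at $Z$. Its altitude $\rho$ from $Z$ satisfies $\cosh\rho\ge\cos(\pi/b)/\sin(\pi/c)\ge1/(2\sin(\pi/c))$. The $2c$ triangles around $Z$ contain no other translate of $Z$, so every conjugate of $g$ moves $Z$ a distance at least $\rho$. Its axis therefore has distance at least $(\rho-7)/2$ from $Z$, and this tends to infinity with $c$.
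\end{proof}

Assume $c\ge c_0$, and replace $g$ by a primitive translation along its axis. The preimage of $\langle g\rangle$ in $\pi_1(M)$ is isomorphic to $\Z^2$. Let $f:T^2\to M$ be a PL least area map realizing this subgroup. Its lifts to $\hM$ form a $\Delta$-invariant, locally finite family of annuli. Each annulus $A$ lies at bounded distance from $\psi^{-1}(\ell_A)$, where $\ell_A$ is a translate of the axis of $g$. We need the following from the theory of Freedman, Hass and Scott \cite{FHS}, in the PL form of Jaco and Rubinstein \cite{JR}:
\begin{quote}
The map $f$ is normal, each annulus $A$ is embedded, and $A\cap A'=\emptyset$ whenever $\ell_A\cap\ell_{A'}=\emptyset$.
\end{quote}
(For the last point, disjoint axes project to disjoint simple closed geodesics in some finite cover \cite{S3}, and there the two least area tori are disjoint.) These properties persist when we straighten $f$ and perturb it into general position. So we may assume that normal arcs are straight and that each normal disk consists of at most two flat triangles.

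Let $I_A$ be the open arc of directions at $Z$ that point towards $\ell_A$, and let $\theta_A$ be its midpoint in the circle $\mathbb R/2\pi\Z$. The annulus $A$ separates $\hM$. Let $H_A$ be its closed \emph{outer} side, the one corresponding to the side of $\ell_A$ away from $Z$. If $I_A\cap I_{A'}=\emptyset$, then the two lines are disjoint, so the annuli are disjoint. Looking at their ends, we see that each lies on the inner side of the other, so $H_A\cap H_{A'}=\emptyset$. Hence
\begin{equation}\label{E:close}
|\theta_A-\theta_{A'}|<\epsilon\quad\text{if }\ell_A\cap\ell_{A'}\neq\emptyset\text{ or }H_A\cap H_{A'}\ne\emptyset.
\end{equation}
Put $\Omega=\hM-\bigcup_AH_A$. By \eqref{E:close}, averaging the $\theta_A$ with a partition of unity gives a continuous map
\[
\theta:\hM-\Omega\to\mathbb R/2\pi\Z,\qquad|\theta(x)-\theta_A|<\epsilon\text{ for all }x\in H_A.
\]

Every simple closed curve in $Q$ bounds a disk with at most one cone point, so every closed geodesic fills $Q$. Hence every ray from $Z$ crosses some $\ell_A$, and finitely many of the arcs $I_A$ cover the circle. It follows that $\Omega$ has compact closure. It also follows that, outside a compact set, $\theta(x)$ is within $2\epsilon$ of the direction from $Z$ to $\psi(x)$. The knot $J$ will come from the obstruction to extending $\theta$ over $\Omega$.

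A \emph{segment} is the closure of a component of $\Omega\cap e$, for an edge $e$ of $\hM$. A \emph{polygon} is the closure of a component of $\Omega\cap\tau$, for a face $\tau$. A polygon is convex, so it meets each edge of $\tau$ in at most one segment. The rest of its boundary consists of \emph{sides}, which lie on normal arcs. A \emph{chain} is a connected union of sides. A \emph{band} is a polygon that contains no vertex and meets exactly two edges. The common vertex $v$ of these edges is the \emph{corner} of the band. Each segment of a band has an \emph{inner} end, nearer to $v$, and an \emph{outer} end.

\begin{definition}
Let $s\subset e$ be a segment containing no vertex, and let $x$ be an end of $s$. Let $p\in A\cap e$ be equal to $x$ or lie beyond $x$, on the side away from $s$. We say that $p$ is \emph{visible} from $x$ if $\ell_{A'}\cap\ell_A\ne\emptyset$ for every annulus $A'$ that meets the interval $[x,p]\subset e$. Let $\Lambda(x)$ be the set of annuli having a point visible from $x$.

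The segment $s$ is \emph{wide} if its ends lie on annuli $A$, $A'$ with $|\theta_A-\theta_{A'}|\ge2\epsilon$. A segment of a band is \emph{turning} if some point visible from its outer end lies on a normal arc, in the face containing the band, that runs to the edge opposite the corner.

A polygon is \emph{special} if it contains a vertex, or meets three edges, or is a band with a segment that is both wide and turning.
\end{definition}

The first lemma is a count in the spirit of Kneser's finiteness argument.

\begin{lemma}\label{L:count}
The special polygons have at most ten distinct images in each face of $M$.
\end{lemma}

\begin{proof}
Lift the face to a face $\tau$ of $\hM$. The images lift to closures of complementary regions of the normal arcs in $\tau$. Each is special with respect to some translate of $\Omega$ and the corresponding translate of $Z$. At most three of them contain a vertex. At most one meets all three edges, since two would give a planar embedding of $K_{3,3}$.

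Fix an edge $e$ of $\tau$ and an endpoint $v$ of $e$. It remains to show that at most one of the bands with corner $v$ has a wide turning segment on $e$. Suppose that $s_1$ and $s_2$ are two such segments, with $s_1$ nearer to $v$. Let $x$ be the outer end of $s_1$, and let $p\in A$ be a point visible from $x$ whose normal arc runs to the edge opposite $v$. This arc cannot cross the band containing $s_2$. So $p$ is at or beyond the outer end of $s_2$, and $s_2\subset[x,p]$. By visibility, the lines of the annuli at both ends of $s_2$ meet $\ell_A$. The family of lines is $\Delta$-invariant, so \eqref{E:close} holds at every translate of $Z$. Hence $s_2$ is not wide, a contradiction. The total is at most $3+1+6$.
\end{proof}

Next we extend $\theta$ over the 1-skeleton. Enumerate the annuli, and for each unordered pair $A,A'$ fix a shortest path in the circle between $\theta_A$ and $\theta_{A'}$. Let $s$ be a segment with ends $x,y$ that contains no vertex. The set $\Lambda(x)$ is nonempty, since $x$ is visible from itself. Let $A$ and $A'$ be the first members of $\Lambda(x)$ and $\Lambda(y)$. By \eqref{E:close}, $|\theta(x)-\theta_A|<2\epsilon$ and $|\theta(y)-\theta_{A'}|<2\epsilon$. On $s$, let $\theta$ run by the shortest path from $\theta(x)$ to $\theta_A$, then by the fixed path to $\theta_{A'}$, and then by the shortest path to $\theta(y)$. Extend $\theta$ arbitrarily over the vertices in $\Omega$ and the remaining segments. The \emph{index} of an oriented polygon is the degree of $\theta$ on its boundary.

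\begin{lemma}\label{L:index}
A polygon that is not special has index zero.
\end{lemma}

\begin{proof}
Let $P\subset\tau$ be such a polygon. Sort its sides into six classes, according to the type of the normal arc containing the side and the side of that arc on which $P$ lies. The arcs of two sides in the same class must intersect, since otherwise one would separate the other from $P$. By \eqref{E:close}, the values of $\theta$ on one class lie in an arc of length $4\epsilon$. So the values of $\theta$ on any chain lie in an arc of length $24\epsilon$.

If $P$ meets at most one edge, then $\theta(\partial P)$ lies in an arc of length $28\epsilon$. If $P$ is a band and one of its segments is not wide, then $\theta(\partial P)$ lies in an arc of length $60\epsilon$. Since $60\epsilon<\pi$, the index is zero in both cases.

So we may suppose that $P$ is a band with corner $v$, whose segments $s\subset e$ and $s'\subset e'$ are not turning. Let $x,x'$ be their inner ends and $y,y'$ their outer ends. We claim that $\Lambda(x)=\Lambda(x')$ and $\Lambda(y)=\Lambda(y')$.

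Let $p\in A$ be visible from $y$, and let $\alpha$ be its normal arc in $\tau$. Since $s$ is not turning, $\alpha$ ends at a point $p'\in e'$, at or beyond $y'$. Suppose that a normal arc $\beta$ of an annulus $A'$ meets $[y',p']$, and that $\ell_{A'}\cap\ell_A=\emptyset$. Then $\beta$ is disjoint from $\alpha$ and does not cross $P$, so its other end lies in $[y,p]$. This contradicts the visibility of $p$. Hence $p'$ is visible from $y'$, and by symmetry $\Lambda(y)=\Lambda(y')$. The same argument applies at the inner ends, where all the arcs between $v$ and $P$ run from $e$ to $e'$.

By the claim, the same fixed path is used on $s$ and on $s'$. The loop $\theta|_{\partial P}$ traverses it once in each direction. The rest of $\theta|_{\partial P}$ consists of two loops, each within an arc of length $28\epsilon$. So the index is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:knot}]
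By Lemma~\ref{L:index}, $\theta$ extends over the whole 2-skeleton, apart from one interior point of each special polygon. Form a finite graph with a vertex for each component of $\Omega\cap\sigma$, where $\sigma$ ranges over the tetrahedra of $\hM$, and an edge dual to each special polygon. Map it into $\Omega$ in the natural way. The map $\theta$ is defined on the boundary of each component of $\Omega\cap\sigma$ apart from the chosen points, so the indices of the polygons on this boundary sum to zero. Thus the edges, weighted by the indices, form a 1-cycle $z$.

Choose a disk $D\subset\HH$ centered at $Z$ with $\Omega\subset\psi^{-1}(D)$. Far outside $\psi^{-1}(D)$, take an edge loop that is null-homologous in $\hM$ and whose projection winds once around $Z$. It bounds a simplicial 2-chain $S$, and $\theta$ has degree one on it. So $z\cdot S=\pm1$. If $z$ were null-homologous in $\hM$, it would bound in $\psi^{-1}(D)$, and we would have $z\cdot S=0$. Hence the graph contains a loop that is nontrivial in $\pi_1(\hM)\subset\pi_1(M)$.

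Now form the corresponding graph in $M$. Its vertices are the components of $\sigma-f(T^2)$, for tetrahedra $\sigma$ of $M$, and its edges are dual to the images of the special polygons. It contains a homotopically nontrivial loop, and hence a simple one. This gives a homotopically nontrivial knot $J_0\subset M-f(T^2)$. By Lemma~\ref{L:count}, $J_0$ meets each face in at most ten points.

It remains to simplify $J_0$ inside each tetrahedron $\sigma$. Call two normal disks of $f$ in $\sigma$ equivalent if they have the same normal type and their boundaries partition the points of $J_0\cap\partial\sigma$ in the same way. There are at most $7\cdot2^{40}$ classes. Since normal arcs are straight, equivalent disks have homotopic boundaries in $\partial\sigma-J_0$. Choose one disk from each class. The planes of their flat triangles cut $\sigma$ into a bounded number of convex cells. So we can replace the arcs of $J_0\cap\sigma$ by disjoint polygonal arcs with the same endpoints that miss the chosen disks and have a bounded number of straight pieces. The resulting knot $J$ is homotopic to $J_0$. The boundary of every normal disk of $f$ in $\sigma$ is null-homotopic in $\sigma-J$. Redefining $f$ on the interiors of its normal disks, we get a map to $M-J$ that induces the same homomorphism to $\pi_1(M)$.
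\end{proof}

\begin{lemma}\label{L:piece}
Let $J$ be as in Theorem~\ref{T:knot}, and let $W$ be its exterior. Then $W$ is irreducible with incompressible boundary. It has a JSJ piece $X$, possibly equal to $W$, such that $\overline{M-X}$ is a solid torus. The piece $X$ is a Seifert fiber space of hyperbolic type over a disk, and its fibration extends over $M$.
\end{lemma}

\begin{proof}
The knot $J$ does not lie in a ball, so $W$ is irreducible. There is a subgroup $H\cong\Z^2$ of $\pi_1(W)$ that injects into $\pi_1(M)$. So $W$ is not a solid torus, and $\partial W$ is incompressible. Every embedded torus compresses in $M$, so no embedded torus carries $H$. By the characteristic submanifold theorem \cite{JS,AFW}, $H$ is conjugate into a Seifert piece $X$ of $W$.

The orbifold group of the base of $X$ is virtually free, so $H$ contains a power of the fiber. Hence the fiber has infinite order in $\pi_1(M)$, and no component of $\partial X$ lies in a ball. Each component therefore bounds a solid torus in $M$. This solid torus cannot contain $X$, and it must contain $J$, because its boundary is incompressible in $W$. So there is exactly one. Its meridian is not the fiber, so the fibration extends over $M$. By uniqueness of the fibration of $M$, the base of $X$ is the complement in $Q$ of a disk with at most one cone point.
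\end{proof}

\section{Fiber slopes}\label{S3}

We begin by collecting known results. Normal surfaces are always given by their normal coordinates, written in binary. Their components and topological types can be found in polynomial time by the algorithm of Agol, Hass and Thurston \cite{AHT}.

\begin{theorem}\label{T:weight}
Let $N$ be a compact 3-manifold triangulated with $t$ tetrahedra.
\begin{enumerate}
\item If $N$ is closed and reducible, it contains an essential normal sphere of weight $2^{O(t)}$ \cite{JT,HLP}.
\item Suppose $N$ is irreducible with incompressible boundary. If $N$ is closed and contains an incompressible torus, it contains a normal one of weight $2^{O(t)}$. If some essential annulus meets a given boundary torus, then so does a normal essential annulus of weight $2^{O(t)}$ \cite{JT,HLP}.
\item Suppose $N$ is irreducible with incompressible boundary. Its JSJ tori are isotopic to a normal surface of weight $2^{O(t^2)}$ \cite[Proposition 2.4]{Mi}.
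\end{enumerate}
\end{theorem}

For (2), take such a surface with least weight in its isotopy class, and write a multiple of it as a sum of two-sided vertex surfaces. By \cite[Theorem 6.5]{JT}, the summands are incompressible and $\partial$-incompressible tori or annuli, and \cite[Lemma 6.1]{HLP} bounds their weights. In the second case one of them meets the given boundary torus.

\begin{theorem}\label{T:known}
We can certify each of the following.
\begin{enumerate}
\item $N$ is a Seifert fiber space with nonempty boundary. Given Seifert data, we can also certify that such an $N$ is, or is not, homeomorphic to the space with these data \cite{J1}. Moreover, $N$ has Seifert data of size $\poly(t)$ \cite{J2}.
\item $N$ is elliptic \cite{LS}, or $N$ is $S^2\times S^1$ \cite{Iv}.
\item $N$ has incompressible boundary \cite[Theorem 1.7]{La}.
\item Assuming QRH, $N$ is not $S^3$ \cite{Z,BS}.
\end{enumerate}
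\end{theorem}

Let $F$ be a closed two-sided normal surface in $N$. It cuts the tetrahedra into pieces. A piece is \emph{thin} if it lies between two parallel normal disks, and \emph{thick} otherwise. Each tetrahedron has at most six thick pieces. Let $G$ be a regular neighborhood in $N_F$ of the union of the thick pieces. We choose it so that $B=\overline{N_F-G}$ inherits an $I$-bundle structure from the thin pieces. The horizontal boundary $\partial_hB$ lies in the two copies of $F$ in $\partial N_F$. The vertical boundary $\partial_vB=B\cap G$ consists of annuli that miss the 1-skeleton of $N$.

A normal disk in one of the copies of $F$ is \emph{exposed} if it faces a thick piece. There are $O(t)$ exposed disks. Let $E$ be the intersection of $G$ with the copies of $F$. It is a regular neighborhood of the union of the exposed disks.

\begin{lemma}[{\cite[Theorem 9.3]{La}, \cite[Proposition 13]{HH}}]\label{L:cut}
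Let $F$ be a normal sphere, a normal annulus, or a union of $\poly(t)$ disjoint normal tori, of weight $2^{\poly(t)}$. Then a triangulated manifold homeomorphic to $N_F$ can be computed in polynomial time. If $F$ is closed, it contains a copy of $G$ as a subcomplex, and the homeomorphism is the identity on $G$.
\end{lemma}

\begin{proof}
The first statement is in the cited papers. We recall the construction for closed $F$, since it gives the second. The manifold $G$ involves only the thick pieces and the polynomially many thin pieces touching them, so it can be written down from the normal coordinates. The disks that are not exposed are glued together by polynomially many isometries between intervals of integers. So the algorithm of \cite{AHT} finds the Euler characteristic and the boundary curves of each component of $\partial_hB$. Together with the annuli $\partial_vB$, this determines the base surface of each component of $B$, whether the bundle is twisted, and how it is attached to $G$. The base surfaces have polynomially bounded topology, so we can attach small triangulated copies of these $I$-bundles to $G$.
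\end{proof}

Lemma~\ref{L:cut} does not tell us how the boundary tori of $N_F$ are glued together. We only need to compare fiber slopes, and the exposed disks are enough for that.

\begin{definition}
Let $F$ be a union of normal tori. Let $X$ be a component of $N_F$ that is a Seifert fiber space of hyperbolic type, and let $F_0\subset\partial X$ be a copy of a component of $F$. A \emph{fiber cycle} on $F_0$ is a cellular 1-cycle in the union of the exposed disks of $F_0$ that represents a nonzero multiple of the class of a fiber in $H_1(F_0)$.
\end{definition}

\begin{lemma}\label{L:visible}
Suppose that $N$ is irreducible, and that $F$ is incompressible and has least weight in its isotopy class. Then, for $X$ and $F_0$ as above, there is a fiber cycle on $F_0$.
\end{lemma}

\begin{proof}
Let $h\in H_1(F_0;\Q)$ be the class of a fiber. The images in $H_1(F_0;\Q)$ of the homology of $E\cap F_0$ and of $\partial_hB\cap F_0$ are annihilators of each other under the intersection form. So, if there is no fiber cycle, some component $R$ of $\partial_hB\cap F_0$ contains a loop $\gamma$ with $\gamma\cdot h\ne0$. Let $\iota$ be the involution of $\partial_hB$ that exchanges the ends of each $I$-fiber.

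The $I$-fibers over $\gamma$ form a singular annulus from $\gamma$ to $\iota\gamma$. In the universal cover of $X$, the stabilizers of two distinct boundary planes intersect in the fiber subgroup. So a lift of this annulus has both boundary lines in the same plane. Since $R$ is connected, it follows that $\iota R\subset F_0$, and that $\iota\gamma'$ is homotopic to $\gamma'$ in $F_0$ for every loop $\gamma'$ in $R$. But $\iota$ reverses the boundary orientation of $\partial X$. Hence the intersection form vanishes on $R$, and $R$ is planar. Some component $\delta$ of $\partial R$ is therefore essential in $F_0$. As $\delta\cdot\gamma=0$, its slope is not that of the fiber.

Let $A$ be the component of $\partial_vB$ containing $\delta$. It is an incompressible annulus that is not isotopic to a union of Seifert fibers. So it is parallel to an annulus $A'\subset F_0$, across a solid torus $V$. Isotoping $F$ across $V$ replaces $A'$ by $A$, which misses the 1-skeleton. Since $F$ has least weight, $A'$ also misses the 1-skeleton. Every component of $E$ meets the 1-skeleton, so $A'$ is a single component of $\partial_hB$. It contains both $\delta$ and $\iota\delta$, so it is invariant under $\iota$. Then $V$ is an $I$-bundle over a M\"obius band, and the core of $A$ runs twice around $V$. This is impossible, since $A$ is parallel to $A'$ across $V$.
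\end{proof}

\begin{lemma}\label{L:slope}
Let $F$ be a union of normal tori as in Lemma~\ref{L:cut}. Suppose that a component $X$ of $N_F$ is a Seifert fiber space of hyperbolic type with a fiber cycle on $F_0$. Then we can certify that $X$ is of hyperbolic type, and exhibit a fiber cycle of polynomial size on $F_0$ together with a certificate that it is one.
\end{lemma}

\begin{proof}
Triangulate $X$ by Lemma~\ref{L:cut}. By Theorem~\ref{T:known}(1) we can certify its Seifert data, and hence its type. The certificate also contains a normal annulus $A\subset X$ of weight $2^{\poly(t)}$, with a boundary curve on $F_0$. The verifier computes the class of this curve in $H_1(F_0)$, using \cite{AHT}, and checks that it is nonzero. Then $A$ is incompressible, so it is either vertical or boundary-parallel. In the latter case a component of $X_A$ is homeomorphic to $X$. We exclude this using Lemma~\ref{L:cut} and Theorem~\ref{T:known}(1).

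The verifier now knows the class of the fiber in $H_1(F_0)$. Since $E$ is a subcomplex of the triangulation of $X$, a fiber cycle is found by linear algebra.

Such a certificate exists. Take $A$ to be the essential annulus given by Theorem~\ref{T:weight}(2). It lies over an essential arc in the base orbifold. Each orbifold obtained by cutting along this arc has larger Euler characteristic than the base of $X$. So no component of $X_A$ is homeomorphic to $X$.
\end{proof}

A fiber cycle involves only polynomially many cells of $F$, whose positions in the tetrahedra are known. So the intersection number in $F$ of fiber cycles on the two sides of a torus can be computed in polynomial time. It is zero if and only if the two fiber slopes agree.

\section{Representations}\label{S4}

For a field $K$, let $V_n(K)=\operatorname{Sym}^{2n}(K^2)$. This is a representation of $PSL_2(K)$ of dimension $2n+1$. Given $\rho:\pi_1(N)\to SL_2(K)$, let $z_n(\rho)$ be the dimension of the space of 1-cocycles of $\pi_1(N)$ with values in $V_n(K)$. The next lemma is the classical count of cocycles of a Fuchsian group \cite{We}, carried out modulo $p$.

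\begin{lemma}\label{L:cocycle}
Let $N$ be a compact Seifert fiber space, let $n\ge6$, and let $p>2n$ be a prime. Let $\rho:\pi_1(N)\to SL_2(\F_p)$ be a homomorphism for which $V_6(\F_p)$ is absolutely irreducible. Then
\[
z_n(\rho)\ge(2n+1)+\frac n{21}-2.
\]
\end{lemma}

\begin{proof}
By Dickson's theorem, a proper subgroup of $PSL_2(\F_p)$ lies in a Borel subgroup, or is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. None of these acts absolutely irreducibly on the 13-dimensional space $V_6(\F_p)$. So $\pi_1(N)$ maps onto the simple group $PSL_2(\F_p)$, and the cyclic normal subgroup generated by the fiber maps trivially.

Let $x_j$ be the generators of the base orbifold group corresponding to the cone points, and let $m_j$ be the orders of their images. Let $O$ be the base orbifold with its cone orders replaced by the $m_j$, and let $\Gamma$ be its fundamental group. The map to $PSL_2(\F_p)$ factors through $\Gamma$. The group $\Gamma$ is obtained from the free product of a free group of rank $r$ and the groups $\Z/m_j$ by adding $\eta$ relations, where $\eta=1$ if $N$ is closed and $\eta=0$ otherwise. We have
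\[
\chi(O)=1+\eta-r-\sum_j(1-1/m_j).
\]
If $\chi(O)\ge0$, then $\Gamma$ is solvable or $A_5$, which is impossible. So $\chi(O)\le-1/42$.

Write $V=V_n(\F_p)$. If the image of $x_j$ is semisimple, its fixed space in $V$ has dimension $1+2\lfloor n/m_j\rfloor$. Otherwise $m_j=p>2n$ and $x_j$ acts by a single Jordan block, so the same formula holds. Thus $(x_j-1)V$ has dimension at least $2n(1-1/m_j)$. We get a cocycle of the free product by assigning arbitrary values to the free generators and a value in $(x_j-1)V$ to each $x_j$. The extra relation imposes at most $2n+1$ linear conditions. Cocycles of $\Gamma$ pull back injectively to $\pi_1(N)$, so
\begin{align*}
z_n(\rho)&\ge(r-\eta)(2n+1)+2n\sum_j(1-1/m_j)\\
&=(2n+1)-2n\chi(O)+(r-1-\eta).
\end{align*}
Since $r-1-\eta\ge-2$, the lemma follows.
\end{proof}

The following theorem is due to Koiran \cite{Ko} under the generalized Riemann hypothesis; see \cite[\S3]{K1}. Baldwin and Sivek \cite[\S2]{BS} show that QRH suffices.

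\begin{theorem}\label{T:prime}
Assume QRH. Suppose that $u$ integer polynomials in $v$ variables, with degrees at most $d$ and coefficients at most $L$ in absolute value, have a common complex zero. Then they have a common zero over $\F_p$, for some prime $p$ with $\log p\le\poly(u,v,d,\log L)$.
\end{theorem}

\begin{lemma}\label{L:hyp}
Assume QRH. If the interior of $N$ has a complete hyperbolic metric of finite volume, then we can certify that $N$ is not a Seifert fiber space.
\end{lemma}

\begin{proof}
Let $k$ be the number of boundary components of $N$, and put $n=21(k+3)$. The triangulation gives a presentation of $\pi_1(N)$ with $O(t)$ generators and relators, each relator of length at most three. The certificate is a prime $p>2n$ and a homomorphism $\rho:\pi_1(N)\to SL_2(\F_p)$ such that $V_6(\F_p)$ is absolutely irreducible and
\begin{equation}\label{E:small}
z_n(\rho)\le2n+1+k.
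\end{equation}
Both conditions are checked by linear algebra, the first by testing whether the image spans the algebra of $13\times13$ matrices. By Lemma~\ref{L:cocycle}, no Seifert fiber space has such a certificate.

Now let $N$ be hyperbolic, and let $\rho_0$ be a lift of its holonomy to $SL_2(\C)$. Then $\dim H^1(N;V_n(\C))=k$. This is due to Raghunathan \cite{Ra} for $k=0$, and to Menal-Ferrer and Porti \cite{MP} in general. So $\rho_0$ satisfies \eqref{E:small}. Its image is Zariski dense, so $V_6(\C)$ is irreducible. Hence there are $169$ words of length at most $169$ whose images form a basis of $\operatorname{End}V_6(\C)$.

Take as unknowns the entries of the matrices of the generators, and impose the determinant conditions and the relations. The cocycles form the kernel of a matrix $D$ whose entries are polynomials in the unknowns, so \eqref{E:small} is a lower bound on the rank of $D$. We express it as $PDP'=I$, for an identity matrix $I$ of the appropriate size and matrices $P,P'$ of new unknowns. In the same way we require the $169$ chosen words to be linearly independent. Finally we add the equation $(2n)!\,y=1$ in a new unknown $y$. This system has polynomially many equations and unknowns, its degrees are $O(n)$, and its coefficients have $\poly(n)$ digits. It has a complex solution, given by $\rho_0$. Theorem~\ref{T:prime} now provides a certificate of polynomial size.
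\end{proof}

\section{The certificates}\label{S5}

By geometrization, a closed 3-manifold is a Seifert fiber space if and only if any given finite cover of it is. A cover of bounded degree is specified by permutations, and it can be triangulated in polynomial time. So each certificate for a closed manifold may begin by replacing it with a cover whose degree is at most a universal constant. In each step below we describe a test, show that it is sound, and show that the manifolds in question pass it. All normal surfaces in the certificates have weight $2^{\poly(t)}$, and we cut along them by Lemma~\ref{L:cut}.

We first prove Theorem~\ref{T1}. If $\partial M\ne\emptyset$, it is Theorem~\ref{T:known}(1). So assume that $M$ is closed.

\begin{step}\label{st:flat}
Certify the Seifert fiber spaces that are not of hyperbolic type.
\end{step}

These cases are known \cite{Iv,LS,J3}. If $M$ is elliptic, or has $S^2\times S^1$ as a cover of degree at most two, use Theorem~\ref{T:known}(2). Otherwise a cover of bounded degree is a circle bundle over a torus. There, cutting along any incompressible torus gives $T^2\times I$, and Theorem~\ref{T:weight}(2) provides a normal one of bounded weight. We certify that the cut manifold is $T^2\times I$ and check that $b_1\ge2$. A torus bundle with $b_1\ge2$ has monodromy of trace $2$, so it is a Seifert fiber space.

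\begin{step}\label{st:haken}
Certify the Seifert fiber spaces of hyperbolic type that contain an incompressible torus, or whose multiplicities are all less than $c_0$.
\end{step}

The certificate is a normal torus $F$, together with the certificates of Lemma~\ref{L:slope} for both sides of $F$. The verifier checks that the two fiber cycles have intersection number zero. If they do, the fibrations of the pieces match, and $M$ is a Seifert fiber space.

Now let $M$ be as stated. If it has no incompressible torus, its base is one of finitely many spheres with three cone points, and we pass to a cover of bounded degree that is a circle bundle over a surface. So by Theorem~\ref{T:weight}(2) we may take an incompressible torus $F$ of weight $2^{O(t)}$. It is vertical. Either all components of $M_F$ are of hyperbolic type, or one is of hyperbolic type and the other is a twisted $I$-bundle over a Klein bottle. In the latter case we pass to the double cover in which the $I$-bundle becomes $T^2\times I$ and the other piece lifts to two copies, and we replace $F$ by one of its lifts. Finally we give $F$ least weight in its isotopy class. The fiber cycles exist by Lemma~\ref{L:visible}.

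\begin{step}\label{st:small}
Certify the remaining Seifert fiber spaces.
\end{step}

The certificate begins with a subdivision of the triangulation in which each tetrahedron is divided into a bounded number of tetrahedra. There are finitely many combinatorial ways to do this to one tetrahedron, so the verifier can check it. Next comes a normal torus $F$ in the subdivision, with $M_F=X\sqcup U$. We certify that $U$ is a solid torus. By Lemma~\ref{L:slope}, we certify that $X$ is of hyperbolic type and give a fiber cycle $h$ on $\partial X$. Let $Y$ be a parallel copy, pushed slightly into $X$, of the union of the exposed disks of $\partial X$. The verifier checks that
\begin{equation}\label{E:test}
[h]\ne0\quad\text{in }H_1(M-Y;\Q).
\end{equation}
This takes polynomial time, since $Y$ and the support of $h$ lie in $O(t)$ explicit normal disks and so are subcomplexes of a further subdivision of polynomial size. If the fiber of $X$ were the meridian of $U$, then $h$ would bound in $U$. So \eqref{E:test} implies that the fibration of $X$ extends over $M$.

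A Seifert fiber space not covered by Steps~\ref{st:flat} and~\ref{st:haken} satisfies the hypotheses of Theorem~\ref{T:knot}. Subdivide so that the knot $J$ and its exterior $W$ are subcomplexes. Let $X$ be the piece given by Lemma~\ref{L:piece}, and let $F$ be a normal torus in $W$ that is isotopic to $\partial X$ and has least weight among such tori. Its weight is $2^{O(t^2)}$, by Theorem~\ref{T:weight}(3) if it is a JSJ torus, and trivially if it is parallel to $\partial W$. Lemma~\ref{L:visible}, applied in $W$, gives a fiber cycle $h$. The exposed disks of $\partial X$ are the same in $W$ as in $M$.

It remains to check \eqref{E:test}. Let $\mu,\lambda\in H_1(F;\Q)$ span the kernels of the maps to $H_1(U;\Q)$ and $H_1(X;\Q)$. The class $h$ is not a multiple of $\mu$, because the fibration extends. It is not a multiple of $\lambda$, because $X$ has orientable base and nonempty boundary. If $\mu$ and $\lambda$ are proportional, then $H_1(X;\Q)\to H_1(M;\Q)$ is an isomorphism, so $h$ is nonzero already in $H_1(M;\Q)$. Otherwise $h=\alpha\mu+\beta\lambda$ with $\alpha\beta\ne0$. Then $h$ is rationally null-homologous in $M$, and its linking number with its parallel copy in $Y$ is $\pm\alpha\beta\,(\lambda\cdot\mu)\ne0$. In both cases \eqref{E:test} holds. This proves Theorem~\ref{T1}. \qed

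\medskip

We now assume QRH and prove Theorem~\ref{T2}. If some boundary component of $M$ is not a torus, then $M$ is not a Seifert fiber space. If $\partial M$ is a nonempty union of tori, we claim that $M$ is a Seifert fiber space if and only if its double $DM$ is. One direction is clear. Suppose that $DM$ is a Seifert fiber space. If it is irreducible, then $\partial M$ is incompressible in $DM$, so it is vertical or horizontal. Then $M$ is a union of fibers or an $I$-bundle over a torus or Klein bottle. If $DM$ is reducible, it is $S^2\times S^1$, as $b_1(DM)>0$. Then $\pi_1(M)$ is an infinite retract of $\Z$, and $M$ is a solid torus. This proves the claim.

So assume that $M$ is closed and is not a Seifert fiber space. By geometrization, $M$ is not prime, or is irreducible with a hyperbolic piece, or is a Sol manifold, or is a graph manifold that is not geometric.

\begin{step}\label{st:sum}
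Certify the manifolds that are not prime.
\end{step}

The certificate is a normal sphere. Cutting along it and capping off, the verifier writes $M=M_1\#M_2$, where $M_2=S^2\times S^1$ if the sphere does not separate. By Theorem~\ref{T:known}(4) we certify that neither $M_i$ is $S^3$. The verifier checks that $H_1(M_1)$ and $H_1(M_2)$ are not both $\Z/2$. This is sound, because $\RP\#\RP$ is the only Seifert fiber space that is not prime.

The sphere given by Theorem~\ref{T:weight}(1) passes this test unless both groups are $\Z/2$. In that case $M$ has a double cover $M_1'\#M_2'\#(S^2\times S^1)$, where $M_i'$ double covers $M_i$. This cover is not prime, since $M\ne\RP\#\RP$, and it has infinite first homology. So it passes the test.

\begin{step}
Certify the irreducible manifolds with a hyperbolic piece.
\end{step}

The certificate contains a union $F$ of normal tori, possibly empty. We certify that $M_F$ has incompressible boundary by Theorem~\ref{T:known}(3), and that one of its components is not a Seifert fiber space by Lemma~\ref{L:hyp}. This is sound, because cutting a Seifert fiber space along incompressible tori gives Seifert fiber spaces. By Theorem~\ref{T:weight}(3) we may take $F$ to be the JSJ tori.

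\begin{step}
Certify the Sol manifolds.
\end{step}

A cover of degree at most four is a torus bundle whose monodromy $\phi$ has trace at least $7$. As in Step~\ref{st:flat}, we certify that this cover is a torus bundle. The verifier checks that $b_1=1$ and that the torsion subgroup of $H_1$ has order greater than $4$. This order is $|2-\tr\phi|$, so the test forces $|\tr\phi|>2$, and such a bundle is not a Seifert fiber space.

\begin{step}
Certify the graph manifolds that are not geometric.
\end{step}

The certificate contains a union $F$ of normal tori. We certify that every component of $M_F$ is a Seifert fiber space of hyperbolic type. By Lemma~\ref{L:slope} we give fiber cycles on the two sides of one torus, and the verifier checks that their intersection number is nonzero. Suppose that a Seifert fiber space passed this test. Then $F$ would be incompressible, and it would be vertical because no piece is an $I$-bundle. Since the fibrations of the pieces are unique, the two fiber slopes would agree. So the test is sound.

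Now let $M$ be a graph manifold that is not geometric. If some JSJ pieces are twisted $I$-bundles over Klein bottles, pass to the double cover dual to the union of these Klein bottles. Then all JSJ pieces are of hyperbolic type, and the fiber slopes disagree along every JSJ torus. Let $F$ be the union of the JSJ tori, with least weight in its isotopy class. Theorem~\ref{T:weight}(3) bounds its weight, and Lemma~\ref{L:visible} provides the fiber cycles. This proves Theorem~\ref{T2}. \qed

\begin{proof}[Proof of Corollary~\ref{C3}]
A closed prime manifold that is not hyperbolic is a Seifert fiber space or contains an incompressible torus. The first is certified by Theorem~\ref{T1}. The second is certified by Theorem~\ref{T:weight}(2), Lemma~\ref{L:cut} and Theorem~\ref{T:known}(3), as in \cite{HH}. Assuming QRH, a nontrivial connected sum is certified as in Step~\ref{st:sum}, omitting the homology test.
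\end{proof}

\begin{remark}
\begin{enumerate}
\item Theorems~\ref{T1} and~\ref{T2} extend to closed nonorientable manifolds, if Seifert fibrations are understood in the sense of \cite{S2}. Such a manifold is a Seifert fiber space if and only if its orientation cover is, by \cite[Theorem 5.3]{S2} and \cite{MS,DL}.
\item We do not know whether the problem is in P. By the observation after Theorem~\ref{T2}, this would put 3-sphere recognition in P. By Theorem~\ref{T2}, and assuming QRH, the problem is not NP-hard unless NP${}={}$coNP.
\item Since our certificates may pass to a finite cover, they do not in general name the Seifert invariants of $M$.
\end{enumerate}
\end{remark}

\end{document}
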